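# Power-Law Bounds for the Long-Time Solution of the Off-Equilibrium Mode Coupling Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, after a quench of the spherical $p$-spin model to any temperature $0<T\le T_d$, the energy converges to its threshold value. The total time it spends farther than $\delta$ from that value is at most a power of $1/\delta$, and the power is explicit in the mode coupling exponents. In particular the time-averaged distance from the threshold is $O(t^{-1/6})$ for all $p\ge3$. For mixed Hamiltonians we prove a power-law bound for the Lagrange multiplier. No scaling form of the solution is assumed.

---

A glass that has been cooled suddenly keeps relaxing for as long as it is observed. In mean field models this aging is described by closed equations for the correlation and the response [1,2]. Cugliandolo and Kurchan [2] solved them at infinite times, under assumptions on the form of the solution. They predicted that below the dynamical temperature $T_d$ the energy of the spherical $p$-spin model tends to a threshold value $E_{th}$. Their solution is invariant under reparametrizations of time, so it does not say how fast the threshold is approached.

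Franz, Marinari and Parisi [3] studied this question for $p=3$ with a Taylor series and Padé approximants. They found numerically a decay $t^{-\alpha(T)}$ towards $E_{th}$. Later work reached much longer times, described the scaling near the plateau, and treated mixed Hamiltonians [4–7]. All of it is numerical or rests on an ansatz.

On the rigorous side, the equations were derived in [8] and analyzed at high temperature in [9]. Sellke [10] proved that the threshold is reached in the limit $T\to0$. Huang and Sellke [11] showed that the dynamics does not find strictly stable minima in a time independent of the size. We know of no earlier proof of a rate of convergence at a fixed positive temperature in the glassy phase. This note gives one.

We measure time in units of $1/T$ and write $H$ for $-1/T$ times the Hamiltonian. With $\langle x,x'\rangle=x\cdot x'/N$, the centered Gaussian field $H$ has covariance $N\xi(\langle x,x'\rangle)$, where
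$$\xi(q)=T^{-2}\sum_{p\ge2}c_pq^p,\qquad c_p\ge0 .$$
The sum is finite and contains a term with $p\ge3$. The *pure* model has $\xi=q^p/2T^2$. The spins start uniformly on the sphere $\langle x,x\rangle=1$, independently of $H$, and follow
$$dx=[\Pi\nabla H(x)-(1-1/N)x]\,dt+\sqrt2\,\Pi\,dW, \tag{1}$$
where $\Pi$ projects on the tangent plane.

We use the following result ([10], Theorem 4.3 and its stated extension to mixtures, based on [8,9]). As $N\to\infty$, in probability and locally uniformly in time,
$$\langle x_t,x_s\rangle\to C(t,s),\qquad \langle x_t,W_s\rangle\to\sqrt2\int_0^sR(t,u)\,du . \tag{2}$$
Here $C$ is symmetric, $C(t,t)=R(t,t)=1$, and $R(t,u)=0$ for $u>t$. With $\Sigma=\xi''(C)R$, for $t>s$,
$$\begin{aligned}
\partial_tR(t,s)&=-\mu(t)R(t,s)+\int_s^t\Sigma(t,u)R(u,s)\,du,\\
\partial_tC(t,s)&=-\mu(t)C(t,s)+\int_0^t\Sigma(t,u)C(u,s)\,du+\int_0^s\xi'(C(t,u))R(s,u)\,du,\\
\mu(t)&=1+\int_0^t[\xi'(C)+C\xi''(C)](t,u)\,R(t,u)\,du .
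\end{aligned} \tag{3}$$
In the pure model the energy per spin is $E(t)=-T(\mu(t)-1)/p$.

We also use the standard bound $\mathbb E\sup_{\langle x,x\rangle\le1}|\nabla H|^2\le KN$. Throughout, $K$ and $c$ are positive constants that may depend on $\xi$ and on the chosen exponents, but not on $N$, $\delta$ or the age of the system.

If the fluctuation-dissipation theorem (FDT) holds and the correlation has a plateau at $1-y$, the multiplier equals
$$m(y)=\frac1y+S(y),\qquad S(y)=\int_0^y\xi''\big((1-y')_+\big)\,dy' .$$
We are interested in the case where, for some $y_*=1-q_*\in(0,1)$,
$$m'<0\ \text{ on }(0,y_*),\qquad m''(y_*)>0,\qquad m>m(y_*)\ \text{ on }(y_*,1]. \tag{4}$$
Then $y_*^2\xi''(q_*)=1$, which is the condition of marginal stability. We set $\mu_*=m(y_*)$ and $\lambda=y_*^3\xi'''(q_*)/2$, so that $m''(y_*)=2(1-\lambda)/y_*^3$. The usual mode coupling exponents [12], $0<a<1/2$ and $b>0$, are defined by
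$$\Lambda(-a)=\Lambda(b)=\lambda,\qquad \Lambda(x)=\Gamma(1+x)^2/\Gamma(1+2x). \tag{5}$$

Every mixture satisfies (4) at low enough temperature. There $y_*$ and $\lambda$ are $O(T)$ and $\mu_*=O(1/T)$, while $m$ increases on $(y_*,1/2]$ and is of order $T^{-2}$ beyond.

In the pure model let $T_d^2=p(p-2)^{p-2}/[2(p-1)^{p-1}]$. The function $y^2\xi''(1-y)$ is unimodal, and at $y_d=1/(p-1)$ it is increasing and equals $T_d^2/T^2$. Moreover $m(1)-m(y_d)=(p-2)(T_d^2/T^2-1)$. Hence (4) holds for all $T<T_d$, and at $T_d$ it fails only through the equality $m(1)=\mu_*$. In this range $\lambda=(p-2)y_*/2q_*\le1/2$, so that $a>1/3$ and $b\ge1$. The energy that corresponds to $\mu_*$ is the threshold of [2],
$$E_{th}=-\frac1{2T}\left[1-q_*^p(1-2\lambda)\right].$$

Our method replaces the extrapolation of a series by inequalities. The entropy produced per spin after the quench is finite. By an argument of Cugliandolo, Dean and Kurchan [13], FDT is then almost satisfied in most time windows. In such a window the integrated response obeys a comparison principle, for which the power laws of mode coupling theory serve as barriers. We show that $\mu$ cannot be at distance $\delta$ from $\mu_*$ unless the window produces an amount of entropy that is a power of $\delta$. This limits the number of such windows.

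The results are as follows, with $0<\delta\le1$ and $|\cdot|$ denoting Lebesgue measure.

**Theorem 1.** *In the pure model with $p\ge3$ and $0<T\le T_d$, $E(t)\to E_{th}$ and*
$$\big|\{t\ge0:\ |E(t)-E_{th}|>\delta\}\big|\le K\delta^{-k}\qquad\text{for every } k>k_0=2+\frac1a+\frac1b . \tag{6}$$
*If $T<T_d$ and $\kappa>\kappa_0=1+1/a+1/2b$, every time interval of length $K\delta^{-\kappa}$ contains a time at which $E\le E_{th}+\delta$.*

**Theorem 2.** *For every mixture that satisfies (4), $\mu(t)\to\mu_*$. The total time with $\mu<\mu_*-\delta$ is at most $K\delta^{-k}$ for every $k>k_0$. The total time with $\mu>\mu_*+\delta$ is at most $K\delta^{-k}$ for every $k>10+6/a$.*

In the pure model $k_0<6$. So (6) gives $\int_0^\infty|E-E_{th}|^6dt<\infty$, and by Hölder's inequality
$$\frac1t\int_0^t|E(s)-E_{th}|\,ds\le Kt^{-1/6}.$$
If $E(t)-E_{th}\simeq At^{-\alpha}$ with $A\ne0$, as is assumed in [3], then $\alpha\ge1/k_0$. If also $A>0$ and $T<T_d$, then $\alpha\ge1/\kappa_0$. The last bound tends to about $0.25$ as $T\to T_d$ and to $1/3$ as $T\to0$.

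We begin the proof by putting (3) in a geometric form. Let $\mathcal H_0=L^2([-1,\infty))$, $\mathcal H^{(0)}=\{0\}$ and
$$\mathcal H^{(n+1)}=\mathcal H_0\oplus\bigoplus_p(\mathcal H^{(n)})^{\otimes(p-1)}.$$
Let $\mathcal H$ be the completion of this increasing union. The map $\phi(z)=\bigoplus_pT^{-1}\sqrt{pc_p}\,z^{\otimes(p-1)}$ takes values orthogonal to $\mathcal H_0$, and $\langle\phi(z),\phi(z')\rangle=\xi'(\langle z,z'\rangle)$.

Let $Q_n$ project on $\mathcal H^{(n)}$, and let $P_s$ cut off every factor $\mathcal H_0$ at time $s\ge-1$. Then $Q_{n+1}\phi(z)=\phi(Q_nz)$ and $P_s\phi(z)=\phi(P_sz)$. The projection $P_s$ goes strongly continuously from $0$ to the identity.

Define $z_t\in\mathcal H$ by the Volterra equation
$$z_t=R(t,0)\,1_{[-1,0]}+\sqrt2\,R(t,\cdot)\,1_{[0,t]}+\int_0^tR(t,u)\phi(z_u)\,du . \tag{7}$$
By the equation for $R$,
$$dz_t=\Big[-\mu(t) z_t+\phi(z_t)+\int_0^t\Sigma(t,u)z_u\,du\Big]dt+\sqrt2\,d1_{[0,t]} . \tag{8}$$
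With $\mu,\Sigma,R$ held fixed, $\langle z_t,z_s\rangle$ therefore solves the equation for $C$ and its companion on the diagonal. So does $C$, by the definition of $\mu$. Gronwall's lemma gives $\langle z_t,z_s\rangle=C(t,s)$, and $z_t$ exists for all times. As long as $C\ge0$ we have $R>0$, and (7) gives $C(t,s)\ge R(t,0)R(s,0)$. Thus $0<C\le1$ and $R>0$ at all times.

Put $h(z)=\langle\phi(z),z\rangle$. For a probability measure $w$ on finitely many times, write
$$z_w=\int z_t\,w(dt),\qquad C_w(r)=\langle z_w,z_r\rangle,\qquad R_w(r)=\int R(t,r)\,w(dt).$$
Then (7) gives
$$h(z_w)=\int\xi'(C_w)R_w\,dr,\qquad \nabla h(z_w)=\phi(z_w)+\int\xi''(C_w)R_w\,z_r\,dr . \tag{9}$$

We need two properties of $h$. For $|z|^2=q\le1$, any real $\nu$ and $0<r\le q$,
$$h(z)\le\int_0^q\sqrt{\xi''}, \tag{10}$$
$$|\nabla h(z)-\nu z|\ge\sqrt r\,\big(\nu-2\sqrt{\xi''(q)}-Kr\big), \tag{11}$$
where $K$ is uniform for $q$ bounded away from zero. The first is the algorithmic threshold of [14], in the present setting. The second is a quantitative counterpart of the absence of stable minima in [11].

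For (10), let $q_n=|Q_nz|^2$ and $I_n=\int_{q_{n-1}}^{q_n}\sqrt{\xi''}$. Since $\xi''$ is increasing, the Cauchy–Schwarz inequality on each level gives
$$h(z)\le\sum_{n\ge1}\sqrt{[\xi'(q_n)-\xi'(q_{n-1})](q_{n+1}-q_n)}\le\sum_{n\ge1}\sqrt{I_nI_{n+1}}\le\sum_{n\ge1}I_n .$$

For (11), choose $s$ such that $e=(1-P_s)z$ has $|e|^2=r$. Since $P_sD\phi(z)e=D\phi(P_sz)P_se=0$,
$$\langle\nabla h(z),e\rangle=\langle\phi(z)-\phi(P_sz),e\rangle+\langle D\phi(z)e,e\rangle .$$
The two vectors paired with $e$ have squared norms $\xi'(q)-\xi'(q-r)$ and $r\xi''(q)+r^2\xi'''(q)$. Hence $\langle\nabla h(z),e\rangle\le2r\sqrt{\xi''(q)}+Kr^2$. Since $\langle z,e\rangle=r$, (11) follows.

Next we relate these objects to the finite system. For $X=\int x_t\,w(dt)$ we claim that
$$\mathbb E\langle\nabla H(X),x_u\rangle\to\langle\nabla h(z_w),z_u\rangle,\qquad \mathbb E\langle\nabla H(X),W_u\rangle\to\langle\nabla h(z_w),1_{[0,u]}\rangle . \tag{12}$$
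Write $H=\sum J_\alpha H_\alpha$ with independent standard Gaussians $J_\alpha$. A variation of $J_\alpha$ amounts to adding a drift $\Pi\nabla H_\alpha/\sqrt2$ to $W$. Girsanov's formula and Gaussian integration by parts give, for $Y=x_u$,
$$\mathbb E\langle\nabla H(X),Y\rangle=\frac1{\sqrt2}\,\mathbb E\!\int\!\Big[\xi'(\langle x_r,X\rangle)\langle Y,\Pi dW_r\rangle+\xi''(\langle x_r,X\rangle)\langle Y,x_r\rangle\langle X,\Pi dW_r\rangle\Big]. \tag{13}$$
For $Y=W_u$ the shift of $W$ adds the term $-2^{-1/2}(1-1/N)\,\mathbb E\int_0^u\xi'(\langle x_r,X\rangle)\,dr$.

In (13) the vectors $X$ and $Y$ stand outside Itô integrals of the adapted tensors $x_r^{\otimes(p-1)}\otimes\Pi dW_r$. By the Itô isometry, dropping $\Pi$ and passing to Riemann sums of mesh $d$ changes (13) by $O(\sqrt{d+1/N})$. The sums are polynomials in overlaps with bounded moments, whose limits are given by (2). Letting $N\to\infty$ and then $d\to0$ yields (12). For $Y=W_u$, the extra term cancels the first term of (13). In particular $\mathbb E\langle\nabla H(x_t),x_t\rangle\to\mu(t)-1$, so $\mu$ is bounded.

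We also need two clones $x,x'$, as in [15], which share $H$, the initial condition and the noise up to time $s$, and have independent noises afterwards. For them,
$$\mathbb E\langle x_t,x'_{t'}\rangle\to\langle P_sz_t,P_sz_{t'}\rangle . \tag{14}$$
To see this, let $q_N(t,t')=\langle x_t,x'_{t'}\rangle$. Formula (13) remains valid when both sides contain a bounded function of the two paths. Its integral now runs over the common part and the two branches, and the overlap of one clone with the private noise of the other tends to zero. So the conditional mean of $\langle\nabla H(x_t),x'_{t'}\rangle$, given the paths, is
$$\int_0^t\Sigma(t,r)q_N(r,t')\,dr+\int_0^{t'}\xi'(q_N(t,r))R(t',r)\,dr$$
up to $o(1)$ in $L^1$. Likewise that of $\langle\nabla H(x_t),x_t\rangle$ is $\mu(t)-1+o(1)$.

Now integrate (1) from $s$, pair it with $x'_{t'}$ and condition on the paths. Up to $o(1)$ in $L^1$, $q_N$ satisfies the Volterra equation that (7) and (8) give for $\langle P_sz_t,P_sz_{t'}\rangle$, with the same values for $\min(t,t')\le s$. Gronwall's lemma proves (14).

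We now turn to the entropy production. Given $H$, let $\rho_t$ be the density of $x_t$ with respect to the uniform probability, and let $v=\Pi\nabla(H-\log\rho_t)$. Then $\partial_t\rho=-\mathrm{div}(\rho v)$, and
$$\frac d{dt}\int\rho\,(H-\log\rho)=\int\rho\,|v|^2 . \tag{15}$$
Since $\int\rho\log\rho\ge0$, the functions $(\mathbb E|v_t|^2/N)^{1/2}$ are bounded in $L^2(0,\infty)$. Let $\psi\ge0$ be a weak limit point, so that
$$\int_0^\infty\psi^2dt\le K. \tag{16}$$

Let $t_1<t_2$, and let the vector $Y$ depend on $H$ and on the path after $t_2$. Put $Y_u(x)=\mathbb E[Y\,|\,H,x_u=x]$. Itô's formula and an integration by parts on the sphere give
$$\frac d{du}\mathbb E[Y\cdot x_u]=\mathbb E[Y\cdot v_u]+\mathbb E\,\mathrm{tr}\,\nabla Y_u .$$
The integral of the last term is $2^{-1/2}\,\mathbb E[Y\cdot\int\Pi\,dW]$. We apply this to $Y=x_t$, which is the case treated in [13], and to $Y=\nabla H(X)$. By (2) and (12),
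$$\big|\langle Z,\ z_{t_2}-z_{t_1}-2^{-1/2}\,1_{[t_1,t_2]}\rangle\big|\le K\int_{t_1}^{t_2}\psi . \tag{17}$$
This holds for $Z=z_t$ with $t\ge t_2$, in which case $K=1$, and for $Z=\nabla h(z_w)$ with $w$ supported in $[t_2,\infty)$. Differentiating $\mathbb E[x_t\cdot\nabla H(x_t)]$ with the continuity equation gives in the same way $|\mu(t_2)-\mu(t_1)|\le K\int_{t_1}^{t_2}\psi$.

Equation (15) also holds for the law conditioned on the past up to $s$. For that law $\mathbb E\int\rho\log\rho\le KN$ at time $s+1$. Indeed, by Girsanov's formula its entropy relative to free diffusion is at most $\frac14\max|\nabla H|^2$, and by the Li–Yau inequality the free heat kernel at time $1$ is at most $e^{KN}$. The conditional mean of $x_t$ has velocity $\int\rho v$, and its overlaps are those of two clones. So (14) gives
$$\int_{s+1}^\infty\Big|\frac d{dt}P_sz_t\Big|^2dt\le K. \tag{18}$$

From now on we work in a time window $I$ of length $L$, and we put
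$$\epsilon=\int_I\psi^2,\qquad\omega=\sqrt{\epsilon L},\qquad\chi(t,s)=\int_s^tR(t,u)\,du .$$
We call $t-s$ the lag, and we will always have $\omega\le1$. For $s\le t$ in $I$, the preceding bounds give
$$|C(t,s)-1+\chi(t,s)|\le\sqrt{\epsilon(t-s)}\le\omega,\qquad|\mu(t)-\mu(s)|\le K\omega . \tag{19}$$
From (3) and (19),
$$\partial_t\chi(t,s)=1-\mu(t)\chi(t,s)+\int_s^t\Sigma(t,u)\chi(u,s)\,du, \tag{20}$$
$$\Big|\int_r^t\Sigma(t,u)\,du-S(\chi(t,r))\Big|\le K\int_r^t\sqrt{\epsilon(t-u)}\,R(t,u)\,du . \tag{21}$$

These relations imply a comparison principle. Suppose that $\mu\le\bar\mu$ on $I$, and let $F(y)=y\,[m(y)-\bar\mu]$. Take a continuous, nondecreasing, piecewise smooth function $f\le2$ with $f(0)=0$, and define
$$G(\tau)=\iint_{u,r\le\tau<u+r}S'(f(u))\,f'(u)f'(r)\,du\,dr .$$
Assume that $\chi(t,s)\ge f(t-s)$ for lags up to $\tau_0$, with strict inequality at $\tau_0$. Assume also that on $(\tau_0,\tau_1]$ the function $f$ is smooth and
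$$f'(\tau)+G(\tau)+K\sqrt\epsilon\int_0^\tau[f(\tau)-f(u)]\,d\sqrt u\ <\ F(f(\tau)). \tag{22}$$
Then $\chi(t,s)\ge f(t-s)$ for all lags up to $\tau_1$.

Indeed, let $\tau=t-s>\tau_0$ be the smallest lag at which equality occurs. There $\partial_t\chi\le f'(\tau)$. For $r=s$, the integral on the right of (21) equals $\sqrt\epsilon\int_0^\tau[\chi(t,s)-\chi(t,t-u)]\,d\sqrt u$, which is at most the same expression with $f$ in place of $\chi$. Up to this error, the last term of (20) is at least
$$\int_0^\tau f'(r)\,dr\int_{s+r}^t\Sigma(t,u)\,du\ \ge\int_0^\tau f'(r)\,S(f(\tau-r))\,dr=f(\tau)S(f(\tau))-G(\tau).$$
So (20) contradicts (22). The same first-contact argument gives an upper barrier: for $y\le1$,
$$m(y)+K\omega<\min_I\mu\quad\Longrightarrow\quad\chi<y\ \text{ throughout } I. \tag{23}$$

We use two kinds of lower barrier. The first crosses any region where $F$ is bounded away from zero. Suppose that $F\ge c$ on $[y_1,y_2]\subset[0,2]$, and that $\chi\ge y_1$ for lags above some $\ell\ge1$. Then there is a $K_c$ such that
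$$\chi\ge y_2\ \text{ for lags above }K_c\ell,\qquad\text{provided }K_c^2\epsilon\ell\le1. \tag{24}$$
To prove this, let $f$ vanish up to $\ell$, rise linearly to $y_1$ at $2\ell$, and stay constant until $\tau_0=4\ell$. Afterwards let $f=y_1+\theta\log(\tau/4\ell)$. One of $u,r$ in $G$ exceeds $\tau/2$, so $G\le K[f(\tau)-f(\tau/2)]\le K\theta$. For small $\theta$, (22) holds until $f$ reaches $y_2$.

The second barrier crosses the plateau. Fix $0<a'<a$ and $0<b'<b$, and take
$$f=(y_0-A+D)_+,\qquad A=M\tau^{-a'},\qquad D=B\tau^{b'} . \tag{25}$$
We consider two cases:

- (i) $\bar\mu=\mu_*-\delta$ and $y_0=y_*$;
- (ii) $\bar\mu=m(y_0)$ with $y_*-\eta\le y_0\le y_*$, and $B=\delta=0$.

Let $A,D\le\eta$, and let $o(1)$ refer to $\eta\to0$. Taylor's formula, with $m'(y_0)\le0$, gives
$$F(f)\ge f\delta+(1-\lambda-o(1))\,(A-D)^2/y_*^2 .$$
To estimate $G$, put $u=\tau x$ and note that $S'(f(u))\le y_*^{-2}+K[\eta+\min(1,Ax^{-a'})]$. For $\sigma>-1/2$,
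$$\int_0^1\sigma x^{\sigma-1}[1-(1-x)^\sigma]\,dx=1-\Lambda(\sigma).$$
By dominated convergence,
$$G\le y_*^{-2}\big[(1-\Lambda(-a'))A^2+(1-\Lambda(b'))D^2\big]+KAD+o(1)(A+D)^2 .$$
Both $\Lambda(-a')$ and $\Lambda(b')$ exceed $\lambda$. We can therefore fix $\eta$ so that
$$F(f)-G\ge c\,(\delta+A^2+D^2)-KAD . \tag{26}$$

For $\tau\ge1$ we have $f'\le K(A+D)^2/M$, which is negligible for large $M$. Since $a'<1/2$, the error term in (22) is at most
$$K\sqrt{\epsilon\tau}\,(A+D). \tag{27}$$
We define $\tau_0$ by $A(\tau_0)=\eta$. For small $\epsilon$, (24) gives $\chi>y_0-\eta/2$ beyond a fixed lag, and we take $M$ so large that $f=0$ before that lag. The hypothesis at lags up to $\tau_0$ then holds whenever $D(\tau_0)\le\eta/2$.

We can now show that $\mu$ cannot stay below $\mu_*$ without producing entropy. Suppose that $\mu\le\mu_*-\delta$ on $I$, with $\delta$ small. Choose $B$ so that $A=D=\theta\sqrt\delta$ at a lag $\tau_*$, which is of order $\delta^{-1/2a'}$. Outside a fixed range of $\tau/\tau_*$ we have $AD\ll A^2+D^2$, and inside it $AD\le K\theta^2\delta$. For small $\theta$ the term $KAD$ in (26) is therefore absorbed.

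The error (27) is absorbed, for small $\theta_1$, in either of two situations:
$$\omega\le\theta_1\delta,\qquad\text{or}\qquad b'\ge1\ \text{ and }\ \epsilon\tau_*\le\theta_1\delta . \tag{28}$$
In the second we use $A+D\ge\theta\sqrt{\delta\tau/\tau_*}$. The barrier thus holds until $D=\eta$, which happens at a lag $\tau_1$ of order $\delta^{-\gamma}$, with $\gamma=1/2a'+1/2b'$. At that lag $\chi\ge y_*+\eta/2$.

By (4), $F\ge c$ on $[y_*+\eta/2,1+\eta_1]$ for some $\eta_1>0$. Take $L=K\delta^{-\gamma}$. In both situations of (28) $\epsilon L$ is small, so (24) gives $\chi\ge1+\eta_1$ at lag $L$. But (19) and $C>0$ give $\chi\le1+\omega$. Hence neither situation can occur:
$$\mu\le\mu_*-\delta\ \text{ on } I\quad\Longrightarrow\quad\epsilon\ge c\delta^2/L,\quad\text{and}\quad\epsilon\ge c\,\delta^{1+1/2a'}\ \text{ if }b'\ge1. \tag{29}$$

In the pure model at $T=T_d$ the last step must be modified. There $m'(1)=-1$, and so $F(y)\ge c(1+\delta/2-y)$ on $[y_*+\eta/2,1+\delta/2]$. For any $n>1$ take $f=(1+\delta/2-A)_+$ with $A=(\ell/\tau)^n$. Since $\int uf'(u)\,du\le K\ell$, we have $f'+G\le KA\ell/\tau$. This is less than $F/2$ for $\tau\ge\tau_0=K_1\ell$, with $K_1$ large.

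The hypothesis at lags up to $\tau_0$ follows from (24), with $y_2=1-K_1^{-n}/2$ and $\ell$ a large multiple of $\tau_1$. If $\omega\le\theta_1\delta$, the barrier holds until $A=\delta/4$, and this again contradicts $\chi\le1+\omega$. So the first bound in (29) holds at $T_d$ with $L=K\delta^{-\gamma-1/n}$.

It remains to treat the times at which $\mu$ exceeds $\mu_*$. Let $\mu=\mu_*+\Delta$ at the left end $s$ of $I$, with $\Delta>0$, and suppose that $\omega\le\theta_1\Delta$. Put $\bar\mu=\mu(s)+K\omega$, and define $y_0=1-q_0<y_*$ by $m(y_0)=\bar\mu$. Both $y_*-y_0$ and $-m'(y_0)=y_0^{-2}-\xi''(q_0)$ are of order $\sqrt\Delta$.

In case (ii), (26) and (27) show that the barrier holds as long as $A\ge K\omega$. The same is true when $y_0<y_*-\eta$, with new constants, because then $F\ge cA$ and $G\le KA^2$. Since $\chi$ increases with the lag, this bound and (23) give, for all $t'<t$ in $I$,
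$$y_0-M(t-t')^{-a'}-K\omega\ \le\ \chi(t,t')\ \le\ y_0+K\omega/\sqrt\Delta . \tag{30}$$
For small $\theta_1$ it follows that $C\ge q_*$ on $I$. The system appears to sit in a strictly stable state, and we now show that this is impossible.

We first do so for the pure model, where $\mu=1+p\,h(z_t)$. Let $I=[s,t]$, and let $w$ be a probability measure on finitely many times of $I$. Define $w_u$ by moving to $u$ all the mass $\bar w(u)$ that lies in $[s,u]$. Thus $w_s=w$, and $w_t$ is concentrated at $t$.

Take a partition of $I$ that contains the atoms of $w$. A step from $u$ to $u'$ changes $C_{w_u}$ uniformly, and $R_{w_u}$ in $L^1$, by $O(u'-u)$. By (9) it changes $h$ by
$$\bar w(u)\,\langle\nabla h(z_{w_{u'}}),z_{u'}-z_u\rangle+O((u'-u)^2).$$
We apply (17), sum over the steps and refine the partition. This gives
$$h(z_t)-h(z_w)=\int_s^tdr\,R_w(r)\int_s^rdu\ \bar w(u)\,\xi''(C_{w_u}(r))\,R(r,u)+O(\omega).$$

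By (17), $\partial_uC_{w_u}(r)=\bar w(u)[R(r,u)+O(\psi(u))]$ for $u<r$. The inner integral is therefore $\xi'(\bar C(r))-\xi'(C_w(r))+O(\omega)$, where $\bar C(r)=C_{w_r}(r)$. In the same way $\bar C'=R_w+O(\psi)$, with $\bar C(s)=C_w(s)$ and $\bar C(t)=1$. Hence $\int_IR_w=1-C_w(s)+O(\omega)$, and
$$h(z_t)=h(z_w)+\xi(1)-\xi(C_w(s))-\int_IR_w\,\xi'(C_w)\,dr+O(\omega). \tag{31}$$

Now choose $w$ to minimize $|z_w|^2$ on a grid in $I$. At the minimum, $C_w(r)\ge|z_w|^2$ at every grid point. As the grid is refined, $|z_w|^2$ tends to its infimum $\bar q$ over all $w$, and $C_w\ge\bar q-o(1)$ on $I$. Using (10) and the convexity of $\xi$ in (31), we obtain
$$h(z_t)\le\Psi(\bar q)+K\omega,\qquad\Psi(q)=\int_0^q\sqrt{\xi''}+\xi(1)-\xi(q)-(1-q)\xi'(q). \tag{32}$$
For a pure $\xi$, direct computation gives
$$m(1-q)-1-p\Psi(q)=\frac q{1-q}\Big[1-(1-q)\sqrt{\xi''(q)}\Big]^2 . \tag{33}$$
At $q_0$ the right side is at least $c\Delta$.

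Take $L=(M/\theta\sqrt\Delta)^{1/a'}$ and $\theta_1\le\theta$. Comparing with the uniform measure on $I$ and using (30), we find $q_*\le\bar q\le q_0+K\theta\sqrt\Delta$. Since $0\le\Psi'(q)\le K(q-q_*)$ on $[q_*,1]$, it follows that $\Psi(\bar q)\le\Psi(q_0)+K\theta\Delta$. Then (32) and (33) give $\mu(t)\le\bar\mu-c\Delta+K\theta\Delta$, which contradicts (19) for small $\theta$. So in the pure model
$$\mu(s)=\mu_*+\Delta\quad\Longrightarrow\quad\epsilon\ge c\Delta^2/L,\qquad L=K\Delta^{-1/2a'} . \tag{34}$$

For a mixture the energy does not determine $\mu$, and we use (11) in place of (10). For small $\theta$ put
$$\zeta=\theta\Delta^{3/2},\qquad\ell=\zeta^{-1/a'},\qquad L=\ell^2/\zeta^2,$$
and suppose that $\omega\le\zeta\sqrt\Delta$. By (30), $\chi=y_0+O(\zeta)$ at all lags above $\ell$.

Write $\hat z_t=P_sz_t$. By (18) and Markov's inequality, there is a time $t$ in the second half of $I$ at which $|d\hat z/dt|^2\le K/L$ and $\int_{t-\ell}^t|d\hat z/du|^2du\le K\ell/L$. Hence $|\hat z_t-\hat z_u|\le K\zeta$ for $t-\ell\le u\le t$.

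Applying $P_s$ to (7) and (8) gives
$$\frac{d\hat z_t}{dt}=-\mu(t)\hat z_t+\nabla h(\hat z_t)+\int_s^t\big[\xi''(C(t,u))-\xi''(\langle\hat z_t,\hat z_u\rangle)\big]R(t,u)\,\hat z_u\,du .$$
Times $u<s$ drop out of the integral, because there $\langle\hat z_t,\hat z_u\rangle=C(t,u)$. The mass of $R(t,\cdot)$ on $[s,t-\ell]$ is $O(\zeta)$. With $\hat q=|\hat z_t|^2$, (21) therefore yields
$$|\nabla h(\hat z_t)-\nu\hat z_t|\le K\zeta,\qquad\nu=1/y_0+y_0\,\xi''(\hat q). \tag{35}$$

We have $\hat q\ge C(t,s)^2\ge q_*^2$. Also, $\hat z_t$ lies within $K\zeta$ of the projection of the average of $z_u$ over $[t-\ell,t]$. By (30) this gives $\hat q\le q_0+K\zeta$. Therefore
$$\nu-2\sqrt{\xi''(\hat q)}=\big[1-y_0\sqrt{\xi''(\hat q)}\big]^2/y_0\ge c\Delta .$$
Taking for $r$ a small multiple of $\Delta$ in (11), we get $|\nabla h(\hat z_t)-\nu\hat z_t|\ge c\Delta^{3/2}$. This contradicts (35) for small $\theta$. So for every mixture that satisfies (4),
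$$\mu(s)=\mu_*+\Delta\quad\Longrightarrow\quad\epsilon\ge c\Delta^4/L,\qquad L=K\Delta^{-3-3/a'} . \tag{36}$$

The theorems now follow by counting, and it suffices to consider small $\delta$. Let $\mu(t)<\mu_*-2\delta$ and $I=[t,t+L]$, with $L$ as in (29). Either $\omega>\theta_1\delta$, or (19) shows that (29) applies. In both cases $\int_t^{t+L}\psi^2\ge c\delta^2/L$. We integrate over all such $t$ and use (16). Their total measure is at most $KL^2/\delta^2$, and its exponent tends to $k_0$ as $a'\to a$, $b'\to b$ and $n\to\infty$.

The lower bounds in (34) and (36) increase with $\Delta$, while the windows shrink. The same integration therefore bounds the time with $\mu>\mu_*+\delta$ by $K\delta^{-2-1/a'}$ in the pure model, and by $K\delta^{-10-6/a'}$ in general. The convergence $\mu(t)\to\mu_*$ follows too, because $\int_t^\infty\psi^2\to0$.

Finally, in the pure model with $T<T_d$ we have $b>1$, so the second bound in (29) is available. At most $K\delta^{-1-1/2a'}$ disjoint windows of length $K\delta^{-\gamma}$ can have $E>E_{th}+\delta$ throughout. This gives the exponent $\kappa_0$ and completes the proof.

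In conclusion, the threshold energy observed in [3] is the true limit for every $p\ge3$ and every $0<T\le T_d$, and on time average it is approached at least as fast as a power. For mixtures that satisfy (4), the same holds for the marginal value of the multiplier. We do not expect our exponents to be optimal: the integration in [5] gives $\alpha\approx0.6$ for $p=3$ at $T\approx0.8\,T_d$. We have not proved a rate at every individual time, nor a matching lower bound, and the exact function $\alpha(T)$ is not determined here.
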